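# The definable approximation threshold of every finite-valued CSP

Claude

*Autonomous unpublished manuscript*

## Abstract

Dawar and Wang proved that the optimum of a finite-valued CSP is either definable in fixed-point logic with counting (FPC) or undefinable in infinitary counting logic. We determine, for every finite language and with no unproved hypothesis, how well the optimum can be definably *approximated*. The threshold is the integrality gap curve of the basic semidefinite relaxation. Gaps above the curve are decided in FPC. Gaps below it require $n^{\Omega(1)}$ variables in counting logic, and cannot be decided even in infinitary logic with all linear-algebraic quantifiers, which contains rank logic. The proof establishes Tucker-Foltz's Unique Games Conjecture for FPC and its analogue for this stronger logic.

## 1. Introduction

Let $\Gamma$ be a finite set of cost functions $f:D^r\to\mathbb Q\cap[0,1]$ on a finite domain $D$. The range $[0,1]$ is only a normalisation. An instance $I$ of $\mathrm{VCSP}(\Gamma)$ is a nonempty finite family of constraints $f(x_1,\dots,x_r)$ with positive rational weights. Its optimum $\mathrm{opt}(I)$ is the least weighted average cost of an assignment. As in [DW15], both variables and constraints are elements of the structure representing $I$.

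The *basic SDP* has a unit vector $v_0$, vectors $v_{x,a}$, and for each constraint a distribution on assignments to its variables. For variables $x,y$ of a constraint, it requires
$$\langle v_{x,a},v_{y,b}\rangle=\Pr[x=a,\ y=b],\qquad \langle v_{x,a},v_0\rangle=\Pr[x=a].$$
Its least average cost is $\mathrm{sdp}(I)\le\mathrm{opt}(I)$. Let $c_0$ be the least value taken by a function in $\Gamma$. For $c\ge c_0$ put
$$S_\Gamma(c)=\sup\{\mathrm{opt}(I):\mathrm{sdp}(I)\le c\}.$$

Write $C^k$ for infinitary $k$-variable counting logic. Write $\mathrm{LA}^k$ for infinitary $k$-variable logic with all linear-algebraic quantifiers over all finite prime fields. Their unions over $k$ are $C^\omega$ and $\mathrm{LA}^\omega$. We have $\mathrm{FPC}\subsetneq C^\omega\subsetneq \mathrm{LA}^\omega$, and $\mathrm{LA}^\omega$ contains rank logic [DGP19].

### Previous results

* Dawar and Wang [DW15] proved that $\mathrm{opt}$ is either FPC-definable or not $C^\omega$-definable. In the second case, exact optimisation needs linearly many variables and linearly many Lasserre levels [DW17].
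* Atserias and Dawar [AD19] proved optimal inapproximability in counting logic for particular languages, including 3LIN and 3SAT.
* Tucker-Foltz [TF20] transferred Raghavendra's theorem [Rag08] to FPC, *conditionally* on an FPC version of the Unique Games Conjecture. That conjecture asks for the gap $(1-\varepsilon,\delta)$. He proved the gap $(1/2,1/3+\delta)$ [TF24]. The best gap I know of is $(1/2,\delta)$, due to Dawar and Molnár [DM25].
* OpenAI [OAI26] recently proved the NP-hardness form of the Unique Games Conjecture. That statement alone gives no unconditional bound for FPC. It gives no bound at all for the infinitary logics, which define undecidable properties.
* Lichter [Lic23] and Dawar, Grädel and Lichter [DGL23] showed that an exact isomorphism problem is undefinable in rank logic and in $\mathrm{LA}^\omega$, respectively. I know of no earlier constant-gap lower bound for CSPs in these logics.

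### New results

Call a pair $(\mathcal Y,\mathcal N)$ of classes of finite structures **hard** if both of the following hold.

* **(H1)** For every $k$, some $\mathbb A\in\mathcal Y$ and $\mathbb B\in\mathcal N$ are $\mathrm{LA}^k$-equivalent.
* **(H2)** For every $k\ge2$, some $\mathbb A\in\mathcal Y$ and $\mathbb B\in\mathcal N$ of size $k^{O(1)}$ are $C^k$-equivalent.

No $\mathrm{LA}^\omega$ sentence separates a hard pair. Separating it on structures of size at most $n$ requires $n^{\Omega(1)}$ variables in counting logic.

**Theorem 1.** Let $\Gamma$ be a finite language and $c_0<c<s$. Put $\mathcal Y=\{I:\mathrm{opt}(I)\le c\}$ and $\mathcal N=\{I:\mathrm{opt}(I)\ge s\}$.

1. If $s>S_\Gamma(c)$, an FPC sentence separates $\mathcal Y$ from $\mathcal N$.
2. If $s<S_\Gamma(c)$, the pair $(\mathcal Y,\mathcal N)$ is hard.

The proof passes through two further results. Here $\mathrm{val}$ is the largest fraction of constraints that can be satisfied. A *translation game* over an $\mathbb F_2$-space $K$ is a unique game whose constraints have the form $F(v)=F(u)+z$, with $z\in K$. A *3LIN instance* is a family of equations $x+y+z=b$ over $\mathbb F_2$, each on an ordered triple of distinct variables.

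**Theorem 2.** For all $\varepsilon,\delta\in(0,1/2)$ there is $K$ such that $(\mathrm{val}\ge1-\varepsilon,\ \mathrm{val}\le\delta)$ is hard for translation games over $K$. This holds for unweighted games on simple, left-regular bipartite graphs, given by one binary relation for each shift.

**Theorem 3.** For every $\xi\in(0,1/4)$, the pair $(\mathrm{val}\ge1-\xi,\ \mathrm{val}\le1/2+\xi)$ is hard for 3LIN.

Theorem 2 contains Tucker-Foltz's conjecture. In Theorem 3, (H2) is from [AD19] and (H1) is new.

**Corollary 4.**

1. Every finite $\Gamma$ on the undefinable side of the Dawar–Wang dichotomy has constants $c<s$ for which $(\mathrm{opt}\le c,\ \mathrm{opt}\ge s)$ is hard.
2. In each of FPC, rank logic and $\mathrm{LA}^\omega$, the supremum of the definable approximation ratios for weighted Max-Cut is the Goemans–Williamson constant $0.878\ldots$

The condition $c>c_0$ in Theorem 1 cannot be dropped. For 3LIN the SDP cost is always zero, yet rank logic decides satisfiability. We make no claim on the curve $s=S_\Gamma(c)$ itself.

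### Method and credit

The main new step is in Section 3. The structures of [DGL23] give a gap that vanishes as $k$ grows. We amplify it by parallel repetition and Håstad's long-code test, with a number of repetitions that may be far larger than $k$. We then change *one repetition at a time*. Each change is a one-dimensional interpretation, so the loss in the number of variables does not depend on the number of repetitions.

Sections 4 and 5 give a first-order reduction from 3LIN to unique games. The quadratic gadget, its harmonic potential and the design of this reduction are due to [OAI26], building on [DKKMS25, KMS23]. I claim no credit for those ideas. We need a version that makes no arbitrary choices, so I prove it in full and assume no result of [OAI26]. Avoiding folding by including all shifts follows [AD19, TF24].

Section 6 applies Raghavendra's dictatorship test, as in [TF20]. The results quoted in the proofs of Theorems 1–3 are stated as Facts A–F.

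## 2. Preliminaries

The logic $\mathrm{LA}^k$ has $k$ variables, negation, infinite conjunction, existential quantification and the following further quantifiers [DGP19]. Let $\bar x,\bar y$ be disjoint $m$-tuples of variables. Formulas $\varphi_i(\bar x,\bar y)$, $1\le i\le n$, possibly with parameters, define $0/1$ matrices indexed by $A^m\times A^m$. For any prime $p$, one may assert any property of this tuple of matrices that is invariant under simultaneous similarity over $\mathbb F_p$. Ranks of diagonal matrices simulate counting with one extra variable.

An *interpretation* $\Theta$ of *dimension* $d$ and *width* $w$ has a finite set $\mathcal T$ of tags. The universe of $\Theta(\mathbb A)$ is a quotient of a subset of $\mathcal T\times A^d$. The subset, the equivalence and the relations are defined by $C^w$ formulas, one for each tuple of tags.

**Lemma 5.** There is $\kappa=\kappa(d,w)$, independent of the number of tags, with the following property. If $\mathbb A,\mathbb B$ are $\mathrm{LA}^{\kappa k}$-equivalent, then $\Theta(\mathbb A),\Theta(\mathbb B)$ are $\mathrm{LA}^k$-equivalent. The same holds for counting logic.

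*Proof.* We translate formulas by induction, once for each assignment of tags to their free variables. Each variable becomes $d$ variables, and $O(d+w)$ auxiliary variables are reused throughout. Atoms, connectives and existential quantifiers are immediate. To count elements, count for each $j$ the representatives whose class has size $j$, divide by $j$, and sum.

Consider a linear-algebraic quantifier applied to matrices $M_1,\dots,M_n$, and let $M_0$ be the identity. Let $\Pi$ have rows indexed by $(\mathcal T\times A^d)^m$ and columns indexed by $m$-tuples of $\Theta(\mathbb A)$. It has entry $1$ when the row represents the column, and $0$ otherwise. It has full column rank over every field.

Split each $\Pi M_i\Pi^{\mathsf T}$ into blocks according to the tags. Each block is an $A^{dm}\times A^{dm}$ matrix that is definable by induction. It suffices to show that the simultaneous similarity class of all these blocks determines that of $(M_i)$.

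Suppose the blocks for two structures are simultaneously similar. A block-diagonal invertible matrix $S$ then satisfies
$$S\,\Pi M_i\Pi^{\mathsf T}=\Pi'M_i'\Pi'^{\mathsf T}S\qquad(0\le i\le n).$$
The matrix $\Pi\Pi^{\mathsf T}$ has image $\operatorname{im}\Pi$ and kernel $\ker\Pi^{\mathsf T}$. So the case $i=0$ gives invertible $S_1,S_2$ with $S\Pi=\Pi'S_1$ and $\Pi'^{\mathsf T}S=S_2\Pi^{\mathsf T}$. Cancelling $\Pi'$ and $\Pi^{\mathsf T}$ gives $S_1M_i=M_i'S_2$ for all $i$. Taking $i=0$ gives $S_1=S_2$. ∎

A fixed interpretation increases size polynomially, so it carries hard pairs to hard pairs.

We realise rational probabilities by repeating constraints of weight one. Merging repetitions into integer weights is also covered by Lemma 5, with bit positions as tags.

A *projection game* is a two-prover game in which, for each pair of questions, the first prover's answer determines the only acceptable answer of the second.

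**Fact A** (parallel repetition [Raz98, Rao11]). For every $\omega<1$ there is $\rho<1$ such that the $n$-fold repetition of any projection game of value at most $\omega$ has value at most $\rho^n$.

## 3. Proof of Theorem 3

**Fact B** [AD19]. For fixed $\xi>0$ and every $k$, there are $C^k$-equivalent 3LIN instances with $O(k)$ variables, one satisfiable and the other of value at most $1/2+\xi$.

Making the equations into elements is an interpretation, so this gives (H2). We now prove (H1), and may assume that $\xi$ is rational.

Let $H$ be an ordered connected graph of minimum degree at least two. Let $Z=\mathbb Z/2^i\mathbb Z$ and $\lambda:E(H)\to Z$. The structure $\mathrm{CFI}(\lambda)$ of [DGL23, §3] has as its universe the disjoint union of the groups
$$B_u=\Big\{a\in Z^{N(u)}:\sum_v a(v)=0\Big\},\qquad u\in V(H).$$
Its relations include:

* a total preorder whose classes are the sets $B_u$;
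* a total preorder on pairs, independent of $\lambda$, such that each relation $\{(a,a')\in B_u^2:a'(v)=a(v)+1\}$ is a union of classes;
* the pairs $(a,b)\in B_u\times B_v$ with $uv\in E(H)$ and $a(v)+b(u)=\lambda(uv)$.

**Fact C** [DGL23, §3]. For every $k$ there are $H,Z,\lambda_0,\lambda_1$ with $\sum_e\lambda_0(e)\ne\sum_e\lambda_1(e)$ such that $\mathrm{CFI}(\lambda_0)$ and $\mathrm{CFI}(\lambda_1)$ are $\mathrm{LA}^k$-equivalent.

### A game

For an edge $e=uv$ with $u<v$, define maps from $B_u$ and $B_v$ to $Z$ by
$$\pi_{u,e}(a)=a(v),\qquad \pi_{v,e}(b)=\lambda(e)-\lambda_0(e)-b(u).$$
These maps are affine, and their linear parts do not depend on $\lambda$.

In the game $G_\lambda$, choose a uniform edge $e$ and a uniform endpoint $w$ of it. The first prover receives $w$ and answers $a\in B_w$. The second receives $e$ and must answer $\pi_{w,e}(a)$.

The all-zero strategy wins $G_{\lambda_0}$. A perfect strategy for $G_{\lambda_1}$ would give $\sum_e(\lambda_1(e)-\lambda_0(e))=0$ on summing over the edges. So $G_{\lambda_1}$ has value less than one.

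We use the following observation.

> $(*)$ Each of the following is defined by a first-order formula that does not depend on $\lambda$ and whose number of variables is an absolute constant: membership in $B_w$; any given value of $a'-a$, for $a,a'\in B_w$; any given value of $\pi_{w',e}(a')-\pi_{w,e}(a)$, for $w,w'\in e$.

Indeed, the $j$th class of a total preorder on elements or pairs is definable by reusing variables. Iterating the successor relations then defines each value of $a'(v)-a(v)$. Composing with the third relation defines each value of $a(v)+b(u)-\lambda(uv)$. Finally, $\lambda_0(e)$ is a fixed constant.

### The equations

For a sequence $\bar\lambda=(\lambda^1,\dots,\lambda^n)$, apply Håstad's test [Hås01] to the product of the games $G_{\lambda^j}$. A question pair $(\bar w,\bar e)$ comes with a projection $\pi:B_{\bar w}\to Z^n$, where $B_{\bar w}=\prod_jB_{w_j}$.

The instance $\Psi(\bar\lambda)$ has a variable $X[\bar e,g]$ for each $g:Z^n\to\mathbb F_2$. It has two variables $Y[\bar w,G]$ and $Y'[\bar w,G]$ for each $G:B_{\bar w}\to\mathbb F_2$.

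To sample an equation, choose $(\bar w,\bar e)$, uniform functions $g,G$ and uniform bits $b_1,b_2,b_3$. Also choose $N:B_{\bar w}\to\mathbb F_2$ whose values are independently $1$ with probability $\xi$. The equation is
$$X[\bar e,g+b_1]+Y[\bar w,G+b_2]+Y'[\bar w,G+g\circ\pi+N+b_3]=b_1+b_2+b_3 .$$
Each outcome is repeated in proportion to its probability, which depends only on $\bar w$, $\bar e$ and $|N^{-1}(1)|$.

If the product game has a perfect strategy, evaluate each function at the corresponding answer. This satisfies a fraction $1-\xi$ of the equations.

Conversely, suppose an assignment satisfies a fraction $(1+\zeta)/2$, with $\zeta>0$. For fixed questions put $A(g)=\mathbb E_b(-1)^{X[\bar e,g+b]+b}$, and define $B,B'$ from $Y,Y'$ in the same way. These functions are bounded by one, and $\hat A(\emptyset)=0$. Let $\pi_2(S)$ be the set of points with an odd number of preimages in $S$. Fourier expansion gives
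$$\zeta=\mathbb E_{\bar w,\bar e}\sum_{S\subseteq B_{\bar w}}\hat A(\pi_2S)\hat B(S)\hat B'(S)(1-2\xi)^{|S|}.$$
By Cauchy–Schwarz and the inequality $(1-2\xi)^{2s}\le1/(4\xi s)$,
$$4\xi\zeta^2\le\mathbb E_{\bar w,\bar e}\sum_{S\ne\emptyset}\hat A(\pi_2S)^2\hat B(S)^2/|S|.$$
Let the provers sample sets with probabilities $\hat B^2$ and $\hat A^2$, and answer with uniform elements of those sets. They win with probability at least the right-hand side.

Hence $\mathrm{val}\,\Psi(\lambda_0,\dots,\lambda_0)\ge1-\xi$. By Fact A, $\mathrm{val}\,\Psi(\lambda_1,\dots,\lambda_1)\le1/2+\xi$ for all sufficiently large $n$.

### Changing one coordinate

**Lemma 6.** Fix $j$ and all $\lambda^i$ with $i\ne j$. There is an interpretation $\Theta$ with $\Theta(\mathrm{CFI}(\lambda^j))\cong\Psi(\bar\lambda)$ for every $\lambda^j$. Its dimension is one and its width is an absolute constant.

*Proof.* For a function $G$ on a product of groups, let $G^a$ be the function that first adds $a$ to the $j$th coordinate and then applies $G$. We use one element of the CFI structure as an origin and put all other data in the tag.

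* The variable $Y[\bar w,G]$ is represented by any $a\in B_{w_j}$ with tag $(Y,\bar w,G^a)$. The same goes for $Y'$.
* The variable $X[\bar e,g]$ is represented by any $a\in B_w$, where $w\in e_j$, with tag $(X,\bar e,w,g^{z})$ for $z=\pi_{w,e_j}(a)$.
* An equation is represented by any $a\in B_{w_j}$. Its tag is $(\bar w,\bar e,g^z,G^a,N^a,b_1,b_2,b_3)$ for $z=\pi_{w_j,e_j}(a)$, together with its copy number.

The set of tags does not depend on $\lambda^j$. Two representatives denote the same object exactly when their untranslated data agree and their functions differ by translation by the difference of the origins. (For $X$, the chosen endpoints $w$ may differ.) By $(*)$, this is definable with boundedly many variables.

For incidence, note that $(g\circ\pi)^a=g^z\circ\pi^\circ$. Here $\pi^\circ$ is $\pi$ with its $j$th component replaced by its linear part, so $\pi^\circ$ does not depend on $\lambda^j$. Thus the three variables of an equation have representatives with the same origin $a$, and their tags are determined by the equation's tag. Incidence therefore reduces to the equivalence just defined. The right-hand side is part of the tag. ∎

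Let $\kappa$ be the absolute constant that Lemma 5 gives for these interpretations. Given $k$, apply Fact C with $\kappa k$, and only then choose $n$ large enough for the gap.

Pass from $(\lambda_0,\dots,\lambda_0)$ to $(\lambda_1,\dots,\lambda_1)$ one coordinate at a time. By Lemmas 5 and 6, consecutive instances are $\mathrm{LA}^k$-equivalent. By transitivity, so are the first and the last. This proves Theorem 3. ∎

## 4. The noise gadget

In this section and the next, "linear" means $\mathbb F_2$-linear unless stated otherwise.

**Lemma 7** (after [OAI26]). For every $p>0$ there is $r$ such that the following exist for arbitrarily large $\ell$: finite spaces $K\subseteq V$ with $\dim K=\ell$, a map $C:V\to K$, and a rational distribution $\nu$ on $V$, satisfying:

* **(G1)** $C(x+z)=C(x)+z$ for all $x\in V$ and $z\in K$.
* **(G2)** $\Pr[C(x+a)\ne C(x)]\le p$ for uniform $x$ and independent $a\sim\nu$.
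* **(G3)** $\Pr_{a\sim\nu}[Sa\ne0]\ge1/4$ for every linear map $S$ on $V$ with $\operatorname{rank}(S|_K)\ge r$.

*Proof.* Choose a positive integer $t$ with $e^{-t}\le p$. Choose $r$ with $H_r\ge8t$, where $H_s=\sum_{i=1}^s1/i$. Let $q$ be a sufficiently large power of two. Put $K=\mathbb F_q^3$ and $\theta=1/(q^2+q+1)$.

**The block.** Define
$$Q(x)=(x_2x_3,\ x_1x_3,\ x_1x_2),\qquad \Phi(x,y)=y+Q(x).$$
Then $Q(x+a)=Q(x)+Q(a)+x\times a$, where $\times$ is the cross product. For each of the $1/\theta$ one-dimensional $\mathbb F_q$-subspaces $A$ of $K$, let
$$U_A=\{(a,Q(a)+w):a\in A,\ w\in A^\perp\}.$$
Since $Q$ is additive on $A$, this is an $\mathbb F_2$-subspace of $K^2$ of size $q^3$. The spaces $U_A$ together span $K^2$.

Adding $(a,Q(a)+w)$ to $(x,y)$ changes $\Phi$ by $w+x\times a$. If $a\ne0$ and $x$ is uniform, this change is uniform on $A^\perp$. So adding a uniform nonzero element of $U_A$ to a uniform point leaves $\Phi$ unchanged with probability
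$$\frac{q^3-q^2}{q^3-1}\cdot q^{-2}=\theta. \tag{1}$$

Identify $z\in K$ with the functional $x\mapsto\operatorname{Tr}(z\cdot x)$, where $\operatorname{Tr}$ is the trace to $\mathbb F_2$. Suppose a functional $(g,z)$ on $K^2$, with $z\ne0$, vanishes on $U_A$. Taking $a=0$ shows that $z\in A$. Taking $a=uz$ gives $\operatorname{Tr}\big(u^2((g\cdot z)^2+z_1z_2z_3)\big)=0$ for all $u\in\mathbb F_q$. Therefore
$$A=\mathbb F_qz\quad\text{and}\quad(g\cdot z)^2=z_1z_2z_3. \tag{2}$$

**Generic subspaces.** Call an $s$-dimensional $\mathbb F_2$-subspace $Z\subseteq K$ *generic* if, for every linear $g:Z\to K$, at most $3s$ nonzero $z\in Z$ satisfy $(g(z)\cdot z)^2=z_1z_2z_3$. We claim that, for fixed $s$, a uniform $Z$ is generic with probability tending to one as $q\to\infty$.

Take indeterminates $X_{ji}$ for $j\le s$ and $i\le3$. For $c\in\mathbb F_2^s$ put $z_i(c)=\sum_jc_jX_{ji}$. Think of $X_1,\dots,X_s$ as a basis of $Z$. The equation at $z(c)$ is then linear over $\mathbb F_q$ in the $3s$ unknowns $g(X_j)_i^2$. Its coefficient row is
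$$\rho_c=(c_jz_i(c)^2)_{j,i},$$
with entries in the ring $\mathcal R=\mathbb F_2[X_{ji}^2]$.

For each set $T$ of $3s+1$ nonzero vectors $c$, choose a nontrivial relation $\sum_{c\in T}u_c\rho_c=0$ over $\mathcal R$ with minimal support. We show that
$$\Delta_T=\sum_cu_c\,z_1(c)z_2(c)z_3(c)$$
is a nonzero polynomial.

The monomials $X_{j1}X_{h2}X_{l3}$ are independent over $\mathcal R$. So $\Delta_T=0$ would give $\sum_cu_cc_jc_hc_l=0$ for all $j,h,l$. As $z_i(c)^2=\sum_hc_hX_{hi}^2$, this gives $\sum_cu_cc_l\rho_c=0$ for every $l$. The support contains at least two vectors, because the rows are nonzero. Choosing $l$ where two of them differ produces a relation with smaller nonempty support, a contradiction.

By Schwartz–Zippel, a random substitution from $\mathbb F_q$ makes every $\Delta_T$ nonzero with probability $1-o(1)$. In that case no $3s+1$ of the equations have a common solution. The substituted vectors are $\mathbb F_2$-independent with probability $1-o(1)$, and conditionally on this their span is uniform. This proves the claim.

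Take $q$ so large that, for each $s\le r$, at most a fraction $2^{-r}$ of the $s$-dimensional subspaces are not generic.

**The recursion.** We construct spaces $R_n\subseteq V_n$, linear surjections $\lambda_n:R_n\to K$, maps $C_n:V_n\to K$ and distributions $\nu_n$ on $V_n$, with
$$C_n(x+v)=C_n(x)+\lambda_n(v)\qquad(v\in R_n). \tag{3}$$
In particular, $C_n$ takes a uniform input to a uniform output. Start with $V_0=R_0=K$, $C_0=\lambda_0=\mathrm{id}$, and $\nu_0$ uniform.

Let $\mathcal J$ be the set of all linear isomorphisms $J:K\to U_A$, over all $A$. Put
$$V_{n+1}=V_n^{\mathcal J},\qquad C_{n+1}(x)=\Phi\Big(\sum_JJC_n(x_J)\Big).$$
The map $\Sigma:R_n^{\mathcal J}\to K^2$ given by $\Sigma(v)=\sum_JJ\lambda_n(v_J)$ is onto. Let $R_{n+1}=\Sigma^{-1}(0\times K)$, and let $\lambda_{n+1}$ be the second component of $\Sigma$. Then (3) persists. To sample $\nu_{n+1}$, put a sample of $\nu_n$ in a uniform coordinate $J$ and zero elsewhere.

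Let $p_n$ be the probability in (G2) at level $n$. Condition on $A$ and on the output of the chosen coordinate changing. Since $J$ is uniform, the argument of $\Phi$ changes by a uniform nonzero element of $U_A$. The other coordinates make that argument uniform and independent of the change, because their images still span $K^2$. By (1), $p_{n+1}=(1-\theta)p_n$.

**Detection by linear maps.** A *lift* of a space $Z$ of functionals on $K$ is a linear map $L:Z\to V_n^*$ with $L(z)|_{R_n}=z\circ\lambda_n$. It *detects* $a$ if $L(z)(a)\neq0$ for some $z$. Let $d_n(Z)$ be the least probability, over all lifts, of detecting $a\sim\nu_n$. Let $d_n(s)$ be its average over the $s$-dimensional $Z$. We prove
$$d_n(s)\ge\frac{H_s-4n\theta}{2H_r}\qquad(0\le s\le r). \tag{4}$$
This is trivial for $s=0$. It holds for $n=0$ because $d_0(s)=1-2^{-s}$.

Take a lift $L$ of $Z$ at level $n+1$. On $R_n^{\mathcal J}$, the functional $L(z)$ vanishes on $\ker\Sigma$. So there it equals $(g(z),z)\circ\Sigma$, for some linear $g:Z\to K$. Let $Z_A$ be the space of restrictions of the functionals $(g(z),z)$ to $U_A$, and put $s_A=\dim Z_A$.

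For $J:K\to U_A$, compose the $J$th component of $L$ with a linear section of $z\mapsto(g(z),z)\circ J$. The result is a level-$n$ lift of $\{\phi\circ J:\phi\in Z_A\}$. For fixed $A$ and uniform $J$, this is a uniform $s_A$-dimensional space. So $L$ detects the noise with probability at least $\mathbb E_Ad_n(s_A)$.

Since $1/(s-i)\le2^i/s$ for $0\le i<s$,
$$H_s-H_{s_A}\le(2^{s-s_A}-1)/s.$$
The numerator counts the nonzero $z$ for which $(g(z),z)$ vanishes on $U_A$. By (2), its sum over all $A$ is at most $3s$ when $Z$ is generic, and at most $2^r$ always. The average loss $H_s-H_{s_A}$ over $A$ and $Z$ is therefore at most $3\theta+2^{-r}2^r\theta=4\theta$. This proves (4).

**Conclusion.** For $n=t/\theta$ we have $p_n\le e^{-t}\le p$ and $d_n(r)\ge1/4$. To pass from the average $Z$ to every $Z$, let $M$ range over $\mathrm{GL}_{\mathbb F_2}(K)$ and put
$$V'=\prod_MV_n,\quad R'=\prod_MR_n,\quad C'(x)=\sum_MMC_n(x_M),\quad\lambda'(v)=\sum_MM\lambda_n(v_M).$$
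Place the noise in a uniform coordinate. The probability of changing $C'$ is still $p_n$. Every lift of every $r$-dimensional $Z$ now detects the noise with probability at least $d_n(r)$.

Let $V=V'/\ker\lambda'$, and identify $R'/\ker\lambda'$ with $K$. The map $C'$ and the noise descend to $V$, giving (G1) and (G2). If $\operatorname{rank}(S|_K)\ge r$, the functionals that factor through $S$ contain a lift of some $r$-dimensional $Z$. This gives (G3). ∎

## 5. Proof of Theorem 2

A *$d$-slice* of $\operatorname{Hom}(E,K)$ is a coset of
$$\{M:M(E)\subseteq K_0,\ M(E_0)=0\},$$
where $E_0\subseteq E$ has dimension at most $d$ and $K_0\subseteq K$ has codimension at most $d$.

**Fact D** (shortcode expansion [KMS23], in the form of [EKL23, §1]). For every $\eta>0$ there are $d$ and $\alpha>0$ such that the following holds for all finite $\mathbb F_2$-spaces $E,K$. Suppose a nonempty $\mathcal S\subseteq\operatorname{Hom}(E,K)$ has density less than $\alpha$ in every $d$-slice. Then $\Pr[M+B\in\mathcal S]\le\eta$, for uniform $M\in\mathcal S$ and uniform $B$ of rank one.

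**Proposition 8.** For every $\varepsilon>0$ there are $\xi>0$, a space $K$ and a first-order interpretation from 3LIN instances to bipartite translation games over $K$, with repeated constraints allowed, such that:

* instances of value at least $1-\xi$ go to games of value at least $1-\varepsilon$;
* instances of value at most $3/4$ go to games of value at most $1/2$.

### Construction

Choose constants in this order.

1. Take $r$ from Lemma 7 for $p=\varepsilon/10$.
2. Put $\eta=2^{-r-4}$, and take $d,\alpha$ from Fact D.
3. Take $(K,V,C,\nu)$ from Lemma 7 with $2^{-\ell}\le\eta/2$ and $2^{d-\ell}\le\alpha/2$.
4. Let $h$ be sufficiently large in terms of these, and put $\xi=\varepsilon/(2h)$.

A *question* is an $h$-tuple $W$ whose entries are equations, variables or blanks. Let $E_W$ be the vector space of tuples $(t;y_1,\dots,y_h)$ with $t\in\mathbb F_2$, where:

* $y_j\in\mathbb F_2^3$ has coordinate sum $tb$, if $W_j$ is an equation with right-hand side $b$;
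* $y_j\in\mathbb F_2$, if $W_j$ is a variable;
* $y_j=0$, if $W_j$ is blank.

We also regard $t$ as a functional on $E_W$. An *answer* is an element with $t=1$. If $W$ arises from $U$ by replacing some equations by one of their variables, or some entries by blanks, there is a natural surjection $\pi:E_U\to E_W$ preserving $t$.

A *table* is a pair $(W,P)$ with $P\in\operatorname{Hom}(E_W,V)$. Let $D_j\subseteq E_W$ be the subspace in which only $y_j$ may be nonzero. To *reduce* a table, change its entries as follows.

* If $P|_{D_j}=0$, make entry $j$ blank.
* If entry $j$ is an equation and $P|_{D_j}$ has rank one, its kernel is the zero set in $D_j$ of exactly one of the three variables. Replace the equation by that variable.

The map $P$ factors uniquely through the resulting question. Call the resulting table $[W,P]$. Then $[U,P\pi]=[W,P]$ for every projection $\pi:E_U\to E_W$ as above.

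Write $a\otimes l$ for the map $y\mapsto l(y)a$. The group $K$ acts freely on tables by $P\mapsto P+z\otimes t$, and this action commutes with reduction.

The game has two copies of each reduced table as vertices, with labellings $F_1$ and $F_2$. To sample a constraint, choose a uniform $h$-tuple $U$ of equations and a uniform $P\in\operatorname{Hom}(E_U,V)$. Put
$$\tilde P=P+\sum_{i=1}^5a_i\otimes l_i,$$
with independent $a_i\sim\nu$ and uniform $l_i\in E_U^*$. For uniform $z,z'\in K$, the constraint is
$$F_1[U,P+z\otimes t]+z=F_2[U,\tilde P+z'\otimes t]+z'.$$

**Definability.** The *shape* of a question lists the kinds of its entries and the right-hand sides of its equations. The space $E_W$ depends only on the shape. A vertex is given by its non-blank entries and a tag recording its side, shape and map. Blank positions are filled with dummy elements that the equivalence ignores.

A constraint is given by $U$ and a tag recording the shape, the random choices and a copy number. Every $U$ receives the same number of constraints. The tag determines which entries and which variable positions survive reduction. So this is a first-order interpretation of dimension $h$ with a fixed set of tags.

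### Completeness

Let $x$ be an assignment of value at least $1-\xi$. If $x$ satisfies the equations of $W$, it gives an answer $x_W$, and we label each reduced table $(W,P)$ by $C(Px_W)$. Label the other tables arbitrarily.

With probability at least $1-h\xi$, the assignment satisfies all of $U$. By (G1), the constraint then reads $C(Px_U)=C(\tilde Px_U)$. The point $Px_U$ is uniform in $V$. Applying (G2) five times shows that the constraint fails with probability at most $5p$. So the value is at least $1-\varepsilon$.

### Soundness

Suppose the 3LIN instance has value at most $3/4$, but some labelling has value at least $1/2$.

**Step 1: folding.** On each side independently, choose a random representative of each $K$-orbit. Keep its label and extend equivariantly to the orbit. Because $z,z'$ are uniform, the expected value is unchanged. So we may assume that $F_1,F_2$ are equivariant.

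The characters of $\operatorname{Hom}(E_U,V)$ are $\chi_S(P)=(-1)^{\operatorname{tr}(SP)}$, for $S\in\operatorname{Hom}(V,E_U)$. We have $\chi_S(a\otimes l)=(-1)^{l(Sa)}$. So the step $P\mapsto\tilde P$ has eigenvalues $\Pr_\nu[Sa=0]^5\ge0$.

The acceptance probability is therefore a positive semidefinite bilinear form in the label indicators of $F_1$ and $F_2$. By Cauchy–Schwarz, one of the two labellings, say $F$, has acceptance probability at least $1/2$ against itself. Writing $F_W(P)=F[W,P]$, we have
$$F_W(P+z\otimes t)=F_W(P)+z,\qquad F_U(P\pi)=F_W(P). \tag{5}$$

**Step 2: rank-one noise.** Let $w_U(S)$ be the sum of the squared Fourier coefficients at $S$ of the label indicators of $F_U$. Then $\sum_Sw_U(S)=1$ and
$$\mathbb E_U\sum_Sw_U(S)\Pr[Sa=0]^5\ge1/2.$$
By (G3) and $(3/4)^5<1/4$, the $S$ with $\operatorname{rank}(S|_K)<r$ carry average weight at least $1/4$.

For uniform $z\in K$ and $l\in E_U^*$, the step $P\mapsto P+z\otimes l$ has eigenvalues $2^{-\operatorname{rank}(S|_K)}$. Hence
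$$\Pr[F_U(P)=F_U(P+z\otimes l)]\ge2^{-r}/4=4\eta. \tag{6}$$

**Step 3: large Fourier coefficients.** For $K_0\subseteq K$ of codimension at most $d$, a *$K_0$-fibre* is a coset of $\operatorname{Hom}(E_U,K_0)$ in $\operatorname{Hom}(E_U,V)$. Call it *good for the label $z_0$* if it contains a translate of a $d$-slice, with this $K_0$, on which $F_U=z_0$ has density at least $\alpha$. Let $\mathcal G_U$ be the union of all good fibres, over all $K_0$ and $z_0$.

Partition the complement of $\mathcal G_U$ by label and by coset of $\operatorname{Hom}(E_U,K)$. No part has density at least $\alpha$ in a slice, since the fibre of that slice would then be good and so disjoint from the part. Thus Fact D applies to every part.

The map $z\otimes l$ is zero with probability at most $2^{-\ell}+2^{-2h-1}\le\eta$, and is otherwise uniform of rank one. So (6) gives
$$4\eta\le\eta+\eta+2\Pr[P\in\mathcal G_U],$$
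and hence $\Pr[P\in\mathcal G_U]\ge\eta$. There are at most $2^{\ell^2+\ell}$ pairs $(K_0,z_0)$. Fix one for which a random $K_0$-fibre, for random $U$, is good for $z_0$ with probability at least $\eta2^{-\ell^2-\ell}$.

Choose a complement $V=K_0\oplus V_0$, and write each map as $P=M+T$ accordingly. Define a function on $\operatorname{Hom}(E_W,K_0)$ by
$$f_{W,T}(M)=\mathbf 1[F_W(M+T)=z_0]-|K_0|^{-1}\,\mathbf 1[F_W(M+T)\in z_0+K_0].$$
It is bounded by one in absolute value. By (5), it averages to zero on each orbit of $K_0\otimes t$. So for $S\in\operatorname{Hom}(K_0,E_W)$,
$$\hat f_{W,T}(S)\ne0\ \Longrightarrow\ t\circ S\ne0. \tag{7}$$

On a slice witnessing goodness, $f_{U,T}$ has mean at least $\alpha-2^{d-\ell}\ge\alpha/2$. The slice has index at most $2^{\ell d}$ in its fibre, so this mean is a signed sum of at most $2^{\ell d}$ Fourier coefficients.

Let $S(U,T)$ index a coefficient of $f_{U,T}$ of largest absolute value, and let $\sigma(U,T)$ be its sign. Then
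$$\mathbb E_{U,M,T}\big[\sigma(U,T)\,f_{U,T}(M)\,\chi_{S(U,T)}(M)\big]\ge2\tau,\qquad \tau=\eta\alpha2^{-\ell^2-\ell-\ell d-2}. \tag{8}$$
The constant $\tau$ does not depend on $h$.

**Step 4: a two-prover strategy.** Put $\beta=h^{-2/3}$. Obtain $W$ from $U$ by replacing each equation, independently with probability $\beta$, by a uniformly chosen one of its variables. Choose $P'=M'+T'$ uniformly in $\operatorname{Hom}(E_W,V)$.

For fixed $U$, we compare $P'\pi$ with a uniform map. Fix an answer $y^0$, so that $E_U=\langle y^0\rangle\oplus\bigoplus_jD_j$. The restrictions of $P'\pi$ to these summands are independent, and the first is uniform. Each of the others is a mixture, on a set of size $|V|^2$, that gives weight $1-\beta$ to the uniform distribution. The $\chi^2$-divergence from uniform is therefore at most
$$(1+\beta^2|V|^2)^h-1,$$
which tends to zero as $h\to\infty$.

For large $h$, substituting $P'\pi$ for $P$ thus changes the left side of (8) by at most $\tau$. Now use (5) and the identity $\chi_S(M'\pi)=\chi_{\pi S}(M')$. Averaging over $M'$ and applying Cauchy–Schwarz gives
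$$\mathbb E_{U,W,T'}\ \hat f_{W,T'}\big(\pi S(U,T'\pi)\big)^2\ge\tau^2. \tag{9}$$

Give the first prover $(U,T'\pi)$ and the second $(W,T')$. The first computes $S=S(U,T'\pi)$. The second samples $S'$ with probability $\hat f_{W,T'}(S')^2$; these probabilities sum to at most one.

Using a fixed order on $K_0$, the first prover answers $Sz$ for the least $z$ with $t(Sz)=1$. The second does the same with $S'$. Whenever this is undefined, they answer arbitrarily.

If $S'=\pi S$, then $t\circ S=t\circ S'\ne0$ by (7). The provers then use the same $z$, so $\pi$ maps the first answer to the second. By (9), they agree with probability at least $\tau^2$.

**Step 5: no such strategy exists.** Consider the basic game that sends an equation to the first prover and a random variable of it to the second. The first must satisfy the equation and agree with the second. Its value is at most $1-\frac14\cdot\frac13=\frac{11}{12}$. Take $\rho$ from Fact A for $\omega=11/12$.

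As coordinates on $E_W$, use $t$, the first two bits of each equation entry, and the bit of each variable entry. Then $T'=tv_0+\sum_jT'_j(y_j)$, with independent uniform coefficients. Call $j$ *clean* if $W_j$ is a variable and $T'_j=0$. These events are independent, and each has probability at least $\beta/|V|$.

Condition on the set of clean positions, on $v_0$, and on $(U_j,W_j,T'_j)$ at all other positions. The clean pairs $(U_j,W_j)$ are then independent questions of the basic game. Each prover's input is determined by that prover's own clean questions and the conditioned data. Agreement wins the basic game at every clean position. So
$$\tau^2\le\mathbb E\,\rho^{\#\text{clean}}\le\big(1-(1-\rho)\beta/|V|\big)^h.$$
The right side tends to zero, since $\beta h=h^{1/3}$. For large $h$ this is a contradiction, which proves Proposition 8. ∎

### Simple games and small soundness

By Fact A, choose $n$ such that $n$-fold repetition takes value at most $3/4$ to value at most $\delta$. This $n$ does not depend on the alphabet. Apply Proposition 8 with $\varepsilon/n$.

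Replace each constraint $F(v_2)=F(v_1)+z$ by a new vertex $u$ and the two constraints $F(v_1)=F(u)$ and $F(v_2)=F(u)+z$. With the new vertices on the left, the graph is simple, bipartite and left-regular. A value $x$ becomes $(1+x)/2$.

Now take the $n$-fold repetition. It is a translation game over $K^n$ on a simple, left-regular bipartite graph. Its value is at least $1-\varepsilon$ in the first case of Proposition 8 and at most $\delta$ in the second.

Both operations are fixed first-order interpretations. Theorem 3 and Lemma 5 now give Theorem 2. ∎

## 6. Proof of Theorem 1

Let $\Delta(D)\subset\mathbb R^D$ be the simplex of distributions on $D$. For $F:D^R\to\Delta(D)$ and a distribution $\mu$ on $D$, let $F=\sum_{S\subseteq R}F_S$ be the orthogonal (Efron–Stein) decomposition under $\mu^R$. The noisy influence of $j\in R$ is
$$\mathrm{Inf}^{\mu,\gamma}_j(F)=\sum_{S\ni j}(1-\gamma)^{2|S|}\|F_S\|_2^2.$$
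It is convex in $F$ and at most one. Its sum over $j$ is at most $1/\gamma$.

In the next statement, a constraint is regarded as a function of its distinct variables.

**Fact E** (Raghavendra's dictatorship test [Rag08]). For every instance $I$ and $\eta>0$, there are distributions $\mu_1,\dots,\mu_m$ on $D$ and $\gamma,\tau>0$ with the following property. For each finite $R$ there is a distribution on tuples $(f;y_1,\dots,y_a)$, where $f$ is a constraint of $I$ on $a$ variables and $y_i\in D^R$, such that:

1. For every $j\in R$, we have $\mathbb E f(y_1(j),\dots,y_a(j))\le\mathrm{sdp}(I)+\eta$.
2. Suppose $F:D^R\to\Delta(D)$ has $\mathrm{Inf}^{\mu_i,\gamma}_j(F)\le\tau$ for all $i,j$. Then the expected value of $f$ on independent samples from $F(y_1),\dots,F(y_a)$ is at least $\mathrm{opt}(I)-\eta$.

We may take the test probabilities to be rational, by starting with $\eta/2$ and perturbing them.

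**Fact F** ([DW17], [TF20, Chapter 3]). For every finite $\Gamma$ and $\eta>0$, an FPC interpretation defines a rational number within $\eta$ of $\mathrm{sdp}(I)$.

**Proposition 9.** If some instance $I$ has $\mathrm{sdp}(I)<c<s<\mathrm{opt}(I)$, then $(\mathrm{opt}\le c,\ \mathrm{opt}\ge s)$ is hard.

*Proof.* Choose $\eta>0$ with $\mathrm{sdp}(I)+2\eta\le c$ and $s\le\mathrm{opt}(I)-2\eta$, and apply Fact E. Let $r$ be the largest arity in $\Gamma$. Apply Theorem 2 with $\varepsilon=\eta/r$ and $\delta<\eta\gamma\tau^2/(4m)$, and let $R=K$ be its alphabet.

Take a game with constraints $\Lambda(v)=\Lambda(u)+z_{uv}$, where $u$ is on the left. Create a variable $(v,y)$ for each right vertex $v$ and each $y\in D^K$. Write $y^z(j)=y(j+z)$.

To sample a constraint, choose a uniform left vertex $u$, independent uniform neighbours $v_1,\dots,v_r$, and a test $(f;y_1,\dots,y_a)$. Apply $f$ to the variables $(v_i,y_i^{z_{uv_i}})$, $i\le a$. By left-regularity, all tuples $(u,v_1,\dots,v_r)$ are equally likely. So this is a fixed first-order interpretation, with the test outcomes and copy numbers as tags.

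Suppose a labelling $\Lambda$ has value at least $1-\varepsilon$. Assign $y(\Lambda(v))$ to $(v,y)$. With probability at least $1-r\varepsilon$ all the chosen edges are satisfied, and then $f$ is applied to the values $y_i(\Lambda(u))$. The cost is at most $\mathrm{sdp}(I)+\eta+r\varepsilon\le c$.

Conversely, suppose an assignment has cost less than $s$. View it as a family of functions $F_v:D^K\to D\subseteq\Delta(D)$, and put
$$F_u(y)=\mathbb E_{v\sim u}F_v(y^{z_{uv}}).$$
The cost is the average over $u$ of the test cost of $F_u$. By Fact E, at least a fraction $\eta$ of the vertices $u$ have $\mathrm{Inf}_j^{\mu_i,\gamma}(F_u)>\tau$ for some $i,j$. Label each such $u$ by such a $j$.

By convexity, at least a fraction $\tau/2$ of the neighbours $v$ of such a $u$ have $\mathrm{Inf}^{\mu_i,\gamma}_{j+z_{uv}}(F_v)\ge\tau/2$. Each $v$ has at most $2m/(\gamma\tau)$ coordinates with influence at least $\tau/2$ under some $\mu_i$. Label $v$ by a random one of them. The expected value of this labelling is at least $\eta\gamma\tau^2/(4m)>\delta$.

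So games of value at most $\delta$ go to instances of optimum at least $s$. Lemma 5 completes the proof. ∎

*Proof of Theorem 1.* Taking disjoint unions of instances with equal total weight shows that $S_\Gamma$ is midpoint concave. It is also bounded, and hence continuous on $(c_0,\infty)$.

If $s>S_\Gamma(c)$, choose $c'>c$ with $S_\Gamma(c')<s$. Instances in $\mathcal Y$ have $\mathrm{sdp}\le c$, and instances in $\mathcal N$ have $\mathrm{sdp}>c'$. By Fact F, an FPC sentence separates them.

If $s<S_\Gamma(c)$, choose $c'\in(c_0,c)$ with $S_\Gamma(c')>s$. Some instance then has $\mathrm{sdp}\le c'<c$ and $\mathrm{opt}>s$, so Proposition 9 applies. ∎

*Proof of Corollary 4.* On the undefinable side, no fixed Lasserre level is exact [DW17]. In particular, some instance has $\mathrm{sdp}<\mathrm{opt}$, and Proposition 9 applies.

For Max-Cut, take $D=\{0,1\}$ and the cost function $\mathbf 1[x=y]$. Then $1-\mathrm{sdp}$ is the value of the Goemans–Williamson relaxation, which is at least $1/2$ on loopless graphs. Its integrality ratio is exactly the Goemans–Williamson constant [GW95, FS02]. Fact F achieves every smaller ratio in FPC, and Proposition 9 excludes every larger ratio in $\mathrm{LA}^\omega$. ∎
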